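# The geometric Satake equivalence for $GL_n(\mathbb R)$ and for $SL_n/SO_n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We identify the Langlands dual of the real affine Grassmannian of $GL_n(\mathbb R)$, for every $n$. It is the fibre product, over the quantum Frobenius map, of two copies of quantum $GL_n$ at $q=-1$. Equivariant perverse sheaves form its braided category of representations, and the equivariant derived category is the derived category of those representations. This determines the whole relative Satake category of $SL_n/SO_n$. For every connected real reductive group we also prove the fibre functor conjecture of Chen and Nadler.

## 1. Introduction

### 1.1. The problem and previous results

Let $G$ be a connected reductive algebraic group over $\mathbb R$. Put $O=\mathbb R[[t]]$, $K=\mathbb R((t))$ and $\mathrm{Gr}=G(K)/G(O)$. Let $\mathcal D=D^b_{G(O)}(\mathrm{Gr})$ be the equivariant constructible derived category with complex coefficients, and let $\mathcal P$ be its perverse heart. Both are monoidal under convolution.

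When $G(\mathbb R)$ is connected, Chen and Nadler [CN2, Theorem 1.1] identify $\mathcal D$, $t$-exactly, with the relative Satake category of the corresponding complex symmetric variety. The problem is to describe these categories in Langlands dual terms. The following was known.

* Nadler [Na] identified a semisimple subcategory of $\mathcal P$ with the representations of a reductive group.
* Chen and Nadler described the part of $\mathcal D$ generated from the unit by Hecke operators, in terms of an Ext algebra. They asked for a description of all of $\mathcal D$ [CN2, Remark 1.11]. They conjectured that $\mathcal P$ is braided and that the weight functors give a fibre functor [CN2, Conjecture 1.15]. They expected the dual object to be a quantum supergroup at a root of unity.
* Explicit derived equivalences are known for $GL_n(\mathbb H)$ [CMNO], for the Lorentzian and octonionic groups [CO], and for $U(p,q)$ [CDMN].
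* Chen and Yi [CY] proved purity and parity vanishing for the IC sheaves of symmetric varieties, and gave an algorithm for their stalks.
* For $PGL_2(\mathbb R)$, Macerato and Taylor [MT] showed that $\mathcal P$ is a highest weight category. They identified a block on the odd component, as an abelian category, with the principal block of quantum $SL_2$ at a fourth root of unity.

The variety $SL_n/SO_n$ has roots of type N, so the conjectures of [BZSV] exclude it. To my knowledge, no explicit description of $\mathcal P$ or $\mathcal D$ was available for $GL_n(\mathbb R)$ or $SL_n(\mathbb R)$ with $n\ge3$. The monoidal category had not been identified even for $n=2$.

### 1.2. Results

Let $H$ be the coordinate Hopf algebra of the Dipper–Donkin quantum $GL_n$ at $q=-1$ [DD]. In Lusztig's normalization the parameter is a primitive fourth root of unity. The algebra $H$ is generated by elements $x_{ij}$, $1\le i,j\le n$, subject to

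$$
\begin{aligned}
x_{ik}x_{il}&=x_{il}x_{ik},\\
x_{ik}x_{jl}&=-x_{jl}x_{ik} &&(i>j,\ k\le l),\\
x_{ik}x_{jl}&=x_{jl}x_{ik}-2x_{jk}x_{il} &&(i>j,\ k>l),
\end{aligned}\tag{1}
$$

and by the inverse of $d=\sum_w \operatorname{sgn}(w)\,x_{1,w1}\cdots x_{n,wn}$. The coproduct is $x_{ij}\mapsto\sum_k x_{ik}\otimes x_{kj}$.

The elements $x_{ij}^2$ and $d^{-2}$ generate a central Hopf subalgebra $Z\cong\mathbb C[GL_n]$. Write $y_{ij}$ for the generators of a second copy of $H$, and define

$$
\widehat H=H\otimes_ZH=(H\otimes H)/(x_{ij}^2-y_{ij}^2).
$$

Let $\mathcal C$ be the category of finite-dimensional $\widehat H$-comodules.

**Theorem A.** *Let $G=GL_n$ over $\mathbb R$, with $n\geq1$.*

1. *There is a braided monoidal equivalence $\Phi:\mathcal C\to\mathcal P$. The braiding on $\mathcal C$ is determined by formula (5) below.*
2. *It extends to a $t$-exact equivalence of triangulated categories $D^b(\mathcal C)\simeq\mathcal D$.*

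Grade $\widehat H$ by $\deg x_{ij}=\deg y_{ij}=1$. Let $\mathcal C_0$ consist of the comodules whose matrix coefficients have degree zero. The ratio $u=d_x^{-1}d_y$ of the two determinants satisfies $u^2=1$, so $\mathbb C\oplus\mathbb Cu$ is an algebra in $\mathcal C_0$. Let $\mathcal C_{SL}$ be its category of modules in $\mathcal C_0$.

**Corollary B.** *For $SL_n(\mathbb R)$ we have $\mathcal P\simeq\mathcal C_{SL}$ and $\mathcal D\simeq D^b(\mathcal C_{SL})$. The same holds for the abelian and bounded derived relative Satake categories of $SL_n/SO_n$.*

The first step works for general groups.

**Theorem C.** *Suppose that $G(\mathbb R)$ is connected, or that $G=GL_n$. Then $\mathcal P$ is braided, and the sum of the weight functors is an exact faithful monoidal functor from $\mathcal P$ to super vector spaces.*

This proves part (2) of [CN2, Conjecture 1.15]. The possibility of constructing the braiding by fusion is pointed out in [CN2, Remark 1.16]. Part (1) of the conjecture also asks for a comparison with a braiding defined on the symmetric side, which I do not address.

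### 1.3. Method

The key idea comes from [MT]. The real weight functor, with its action of the component group of the torus, is compatible with fusion along the real line. Once one projective object is known, convolution produces the others.

We fuse two points in both possible orders and compare the results. This gives a triangular $R$-matrix, and a calculation on $\mathbb{RP}^1$ determines it. The construction of [FRT] then gives $\Phi$. Quantum traces of the double braiding, as in the Drinfeld–Reshetikhin construction of central elements, isolate a Steinberg object. This object replaces the highest weight structure used in [MT].

A relation with fourth roots of unity was suggested by Dhillon and Wang, as reported in [MT]. Hecke algebras at $-1$ occur in real Springer theory through work of Grinberg and of Chen–Nadler [CN1]. The two copies of $H$ are reminiscent of the products of two metaplectic Whittaker coefficients in the orthogonal period formula of [ChO].

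## 2. Fusion along the real line

### 2.1. Conventions and standard facts

Let $T$ be a maximal split torus, with cocharacter lattice $\Lambda$. Let $N$ be the unipotent radical of a minimal parabolic containing $T$. For dominant $\lambda$, the orbit $\mathrm{Gr}^\lambda=G(O)t^\lambda$ has real dimension $\langle2\rho,\lambda\rangle$. Put $S_\nu=N(K)t^\nu$.

To avoid half-integer shifts, fix a homomorphism $e:\Lambda\to\mathbb Z$ such that $e(\nu)$ depends only on the component of $t^\nu$ and $e(\nu)\equiv\langle2\rho,\nu\rangle \pmod 2$.

* For $GL_n$ take $e(\nu)=(n-1)|\nu|$, where $|\nu|=\sum\nu_i$.
* If $G(\mathbb R)$ is connected, take $e=0$. Indeed, $(-1)^{\langle2\rho,\nu\rangle}$ is the determinant of $\nu(-1)$ on $\operatorname{Lie}N$. By the Iwasawa decomposition it is also its determinant on the Lie algebra of a maximal compact subgroup containing it. That subgroup is connected.

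We place perverse local systems on $\mathrm{Gr}^\lambda$ in degree $(e(\lambda)-\langle2\rho,\lambda\rangle)/2$. Put $h(\nu)=(e(\nu)+\langle2\rho,\nu\rangle)/2$. We use the following facts from [Na, §§3 and 8.5].

* **(N1)** Convolution is $t$-exact.
* **(N2)** For $F\in\mathcal P$, the space $\omega_\nu(F)=H_c^*(S_\nu,F)$ is concentrated in degree $h(\nu)$.
* **(N3)** The closure of $S_\nu$ lies in $\bigcup_{\nu'\le\nu}S_{\nu'}$. Only finitely many $S_\nu$ meet $\overline{\mathrm{Gr}^\lambda}$, and they have $\nu\le\lambda$. The intersection $S_\lambda\cap\overline{\mathrm{Gr}^\lambda}$ is the affine space $N(O)t^\lambda$.

Nadler works on the components with even-dimensional orbits. His proofs use hyperbolic localization and the dimension estimates inherited from the complex Grassmannian. They apply unchanged to the other components, as in [MT].

By (N2), $\omega=\bigoplus_\nu\omega_\nu$ is exact. By (N3) it kills no simple object, so it is faithful. It carries an action of $\pi_0T(\mathbb R)$, and it is a super vector space by cohomological degree.

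### 2.2. The braiding

Let $\mathrm{Gr}_r\to\mathbb R^r$ be the real Beilinson–Drinfeld Grassmannian. Let $\widetilde{\mathrm{Gr}}_r\to\mathrm{Gr}_r$ be the convolution space of successive modifications at points $p_1,\dots,p_r\in\mathbb R$. For $F_1,\dots,F_r\in\mathcal D$, let $C$ be the proper pushforward of their twisted product, as in [MV, §5].

For an ordering $\sigma$ of the indices, define $C_\sigma$ by making the modifications in that order, with $F_i$ still attached to $p_i$. These sheaves, and the maps between them below, are equivariant for the smooth family of groups $G(\mathbb R[t]/\prod(t-p_i)^m)$, $m\gg0$.

There are two standard, mutually compatible identifications. Where two consecutive points coincide, the two sheaves are replaced by their convolution. Where the points split into two disjoint groups, $C_\sigma$ factorizes as an external product.

We need explicit charts. Given $g_1,\dots,g_r\in G(\mathbb R[t^{\pm1}])$, the partial products

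$$
g_1(t-p_1)\cdots g_i(t-p_i),\qquad 1\le i\le r,\tag{2}
$$

define a point of $\widetilde{\mathrm{Gr}}_r$. Translates of the big cell give local sections of $G(\mathbb R[t^{\pm1}])\to\mathrm{Gr}$. So (2) identifies $\widetilde{\mathrm{Gr}}_r$ locally with $\mathbb R^r\times\mathrm{Gr}^r$, and the twisted product with $\mathbb C\boxtimes F_1\boxtimes\dots\boxtimes F_r$.

Let $U=\{p_1<\dots<p_r\}$, and let $j$ be the inclusion of $\mathrm{Gr}_r|_U$ in $\mathrm{Gr}_r|_{\overline U}$. Since $U$ is convex, these charts and proper base change give

$$
C_\sigma|_{\overline U}\cong Rj_*(C_\sigma|_U).
$$

The factorization isomorphism $C_\sigma|_U\cong C_{\sigma'}|_U$ therefore extends uniquely to an isomorphism $\phi_{\sigma,\sigma'}$ over $\overline U$. Restricting $\phi_{12,21}$ to the origin defines

$$
c_{F_1,F_2}:F_1*F_2\xrightarrow{\ \sim\ }F_2*F_1 .
$$

This is natural on $\mathcal D$ and compatible with shifts.

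**Lemma 2.1.** *The isomorphisms $c$ form a braiding.*

*Proof.* Uniqueness gives $\phi_{123,231}=\phi_{213,231}\,\phi_{123,213}$. It also shows that each factor on the right is obtained from the two-point isomorphism by convolving with the remaining sheaf. At the origin these factors are therefore $1*c_{F_1,F_3}$ and $c_{F_1,F_2}*1$.

Over $p_1<p_2\le p_3$, the map $\phi_{123,231}$ is the factorization isomorphism, again by uniqueness. So its restriction to the face $p_2=p_3$ is the two-point isomorphism for $(F_1,F_2*F_3)$. This proves one hexagon identity. The other follows in the same way from the face $p_1=p_2$. ∎

### 2.3. The fibre functor

Now let the $F_i$ be perverse. Let $\pi:S_{\kappa,r}\to\mathbb R^r$ be the global semi-infinite orbit of total weight $\kappa$ [MV, §6]. Its preimage in $\widetilde{\mathrm{Gr}}_r$ is a union of locally closed pieces indexed by the decompositions $\kappa=\nu_1+\dots+\nu_r$. Under specialization the partial sums $\nu_1+\dots+\nu_i$ can only decrease.

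Each point $s\in S_\nu$ has a unique representative $g_s=t^\nu n_s$ with $n_s\in\ker(N(\mathbb R[t^{-1}])\to N(\mathbb R))$. Use these representatives in (2). This identifies each piece with $\mathbb R^r\times\prod S_{\nu_i}$, and the twisted product on it with the external product.

It follows that $R\pi_!(C|_{S_{\kappa,r}})$ is a finite iterated extension of the constant sheaves with fibres $\bigotimes_i\omega_{\nu_i}(F_i)$. By (N2) they all lie in degree $h(\kappa)$. Hence $R\pi_!(C|_{S_{\kappa,r}})$ is a shifted local system on $\mathbb R^r$.

Take $r=2$ and sum over $\kappa$. Off the diagonal, factorization and the Künneth formula identify the fibre with $\omega(F_1)\otimes\omega(F_2)$. Parallel transport to the origin from the half-planes $p_1<p_2$ and $p_1>p_2$ gives, respectively, isomorphisms

$$
J^+,\ J^-:\ \omega(F_1)\otimes\omega(F_2)\longrightarrow\omega(F_1*F_2).
$$

Both preserve the $\Lambda$-grading and the $T(\mathbb R)$-action.

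*Proof of Theorem C.* It remains to check that $J^+$ is a monoidal structure. Compatibility with the unit is immediate. The two maps in the associativity condition are parallel transport from $p_1<p_2<p_3$ to the origin, through the face $p_1=p_2$ and through the face $p_2=p_3$. They agree because a local system on $\mathbb R^3$ is constant. ∎

Write $R_{F,F'}=(J^+)^{-1}\,\omega(c_{F,F'})\,J^+$.

**Lemma 2.2.** *For $v\in\omega_\mu(F)$ and $w\in\omega_\nu(F')$,*

$$
R_{F,F'}(v\otimes w)\in(-1)^{h(\mu)h(\nu)}\,w\otimes\nu(-1)v\;+\bigoplus_{h(\nu')>h(\nu)}\omega_{\nu'}(F')\otimes\omega(F).
$$

*Proof.* By the definition of $c$, the map $R_{F,F'}$ is the Koszul flip followed by $(J^+)^{-1}J^-$ for the pair $(F',F)$.

For each $m$, the pieces whose first weight $\nu'$ has $h(\nu')\ge m$ form an open subset. These subsets filter our local system by local subsystems. So $(J^+)^{-1}J^-$ preserves the corresponding filtration, and it suffices to compute it on each piece.

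On the piece $\mathbb R^2\times S_\nu\times S_\mu$, formula (2) shows that factorization is the map

$$
(s_1,s_2)\mapsto(s_1,\ b(s_1)s_2),\qquad b(s_1)=g_{s_1}(t+p_2-p_1)\in T(O)N(O).
$$

It acts on sheaves through the equivariance of $F$. The group $N(O)$ and the identity component of $T(O)$ are contractible. So the map $b$ is homotopic to the constant $1$ if $p_1<p_2$, and to the constant $\nu(-1)$ if $p_1>p_2$. The induced map on compactly supported cohomology is accordingly $1$ or $1\otimes\nu(-1)$. ∎

## 3. The dual quantum group

From now on $G=GL_n$, $T$ is diagonal and $N$ is upper triangular. Put $\delta=(n-1,\dots,1,0)$, so that $h(\nu)=\delta\cdot\nu$. Let $X_1$ be the set of $\mu\in\mathbb Z^n$ for which $\mu_n$ and all $\mu_i-\mu_{i+1}$ lie in $\{0,1\}$. Reduction modulo 2 is a bijection $X_1\to(\mathbb Z/2)^n$.

Let $U_\kappa$ be the irreducible representation of $GL_n(\mathbb C)$ of highest weight $\kappa$. For a representation $U$, let $U^{\mathrm{Fr}}$ be the comodule obtained through $Z$. Put $H_1=H/(x_{ij}^2-\delta_{ij})$. We use these facts from [DD] and [Do, §§3.1–3.2].

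* **(Q1)** We have $d^2=\det(x_{ij}^2)$, and $H$ is free over $Z$ on the square-free ordered monomials in the $x_{ij}$. The square of the antipode sends $x_{ij}$ to $(-1)^{i-j}x_{ij}$.
* **(Q2)** The simple $H$-comodules $L(\mu)$ are classified by their dominant highest weights $\mu$, which have multiplicity one. For $\mu\in X_1$, the comodule $L(\mu)$ is simple over $H_1$, and $L(\mu+2\kappa)\cong L(\mu)\otimes U_\kappa^{\mathrm{Fr}}$ for dominant $\kappa$.
* **(Q3)** The Steinberg comodule $L(\delta)$ is injective over $H_1$.

Let $V$ and $V'$ be the $\widehat H$-comodules with coactions $e_j\mapsto\sum_i e_i\otimes x_{ij}$ and $e'_j\mapsto\sum_i e'_i\otimes y_{ij}$. Define an operator $E$ on $V\otimes V$, and likewise on $V'\otimes V'$, by

$$
E(e_i\otimes e_j)=E(e_j\otimes e_i)=e_i\otimes e_j-e_j\otimes e_i\qquad(i\le j).
$$

Comparing coefficients, $E$ commutes with the coaction exactly when, for all $i,j$ and $k\le l$,

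$$
x_{ik}x_{jl}-x_{il}x_{jk}
=\operatorname{sgn}(j-i)(x_{ik}x_{jl}+x_{jk}x_{il})
=\operatorname{sgn}(j-i)(x_{il}x_{jk}+x_{jl}x_{ik}).
$$

These equations are equivalent to (1). Also $E^2=0$, and $\ker E/\operatorname{im}E$ has basis $e_i\otimes e_i$ and matrix coefficients $x_{ij}^2$.

Put

$$
A=\mathbb Z^n\times(\mathbb Z/2)^n,\qquad a_i=(\varepsilon_i,0),\qquad a'_i=(\varepsilon_i,\varepsilon_i).
$$

There is a Hopf map $\widehat H\to\mathbb C[A]$ that kills the off-diagonal generators and sends $x_{ii},y_{ii}$ to $a_i,a_i'$. It grades every comodule by *weights* in $A$. Define

$$
A^+=\{(\lambda,\eta):\ \lambda\text{ is dominant, and }\eta_i=\eta_{i+1}\text{ whenever }\lambda_i=\lambda_{i+1}\}.
$$

Each $a\in A^+$ is uniquely of the form $(\mu+\mu',\ \mu'\bmod2)$ with $\mu$ dominant and $\mu'\in X_1$. Set $L(a)=L(\mu)\boxtimes L(\mu')$, regarded as an $\widehat H$-comodule. If $a=(\lambda,\eta)$, then $L(a)$ has the weight $a$ once, and its other weights $(\nu,\theta)$ have $\nu<\lambda$.

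For dominant $\kappa$, call $s_\kappa=(2\delta+2\kappa,\ \delta\bmod 2)$ a *Steinberg weight*. These are exactly the elements of $A^+$ with $\lambda\equiv0$ and $\eta\equiv\delta$ modulo 2. Put $\mathrm{St}=L(s_0)=L(\delta)\boxtimes L(\delta)$. Then $L(s_\kappa)\cong U_\kappa^{\mathrm{Fr}}\otimes\mathrm{St}$.

**Lemma 3.1.** *The $L(a)$, $a\in A^+$, are the simple objects of $\mathcal C$. The object $\mathrm{St}$ is injective.*

*Proof.* Restrict a subcomodule of $L(\mu)\boxtimes L(\mu')$ along the map $\widehat H\to H_1$ that sets $x_{ij}=\delta_{ij}$. By (Q2) it has the form $M\otimes L(\mu')$ for a subspace $M\subset L(\mu)$.

Let $f\in H$ be a matrix coefficient from $M$ to $L(\mu)/M$. Then $f(x)g(y)=0$ in $\widehat H$ for every matrix coefficient $g$ of $L(\mu')$. The matrix of these $g$ is invertible, so $f(x)=0$. By (Q1) the map $H\to\widehat H$ is injective. Thus $M$ is an $H$-subcomodule, and $L(a)$ is simple.

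Since $\widehat H$ is a quotient of $H\otimes H$, every simple object is a composition factor of some $L(\mu)\boxtimes L(\mu'+2\kappa)$ with $\mu'\in X_1$. Over $\widehat H$ this is $(L(\mu)\otimes U_\kappa^{\mathrm{Fr}})\boxtimes L(\mu')$, whose composition factors are among the $L(a)$.

The quotient of $\widehat H$ by the augmentation ideal of $Z$ is $H_1\otimes H_1$. Since $\widehat H$ is free over $Z$, the coinvariants of $\widehat H$ under this quotient are exactly $Z$ [Mo, Proposition 3.4.3]. So the $H_1\otimes H_1$-coinvariants of any $\widehat H$-comodule form a $GL_n(\mathbb C)$-module, and

$$
\operatorname{Hom}_{\mathcal C}(M,\mathrm{St})=\operatorname{Hom}_{H_1\otimes H_1}(M,\mathrm{St})^{GL_n(\mathbb C)} .
$$

This is exact in $M$, by (Q3) and complete reducibility for $GL_n(\mathbb C)$. ∎

## 4. Construction of the functor

### 4.1. Weights of perverse sheaves

Identify the characters of $\pi_0T(\mathbb R)$ with $(\mathbb Z/2)^n$. Define an additive map $\gamma:\mathbb Z^n\to(\mathbb Z/2)^n$ by

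$$
\gamma(\nu)_j=(n-j)\nu_j+\sum_{i<j}\nu_i .
$$

Give a vector in $\omega_\nu(F)$ the weight $(\nu,\eta)\in A$ if $T(\mathbb R)$ acts on it by $\gamma(\nu)+\eta$. The map $J^+$ respects this grading.

The stabilizer of $t^\lambda$ in $G(O)$ is homotopy equivalent to $\prod GL_{m_i}(\mathbb R)$, with one factor for each block of equal entries of $\lambda$. So the irreducible equivariant local systems on $\mathrm{Gr}^\lambda$ have rank one. They correspond to the characters $\chi$ that are constant on blocks.

The orientation character of $N(O)t^\lambda$ is

$$
\sum_{i<j}(\lambda_i-\lambda_j)(\varepsilon_i+\varepsilon_j)\equiv n\lambda+|\lambda|(1,\dots,1)\pmod 2 .
$$

For the IC sheaf of $(\lambda,\chi)$, the space $\omega_\lambda$ is a line, on which $T(\mathbb R)$ acts by $\chi$ plus this character. Both the orientation character and $\gamma(\lambda)$ are constant on blocks.

The simple objects of $\mathcal P$ can therefore be labelled $\mathrm{IC}(a)$, with $a=(\lambda,\eta)\in A^+$. The sheaf $\mathrm{IC}(a)$ has the weight $a$ once, and its other weights $(\nu,\theta)$ have $\nu<\lambda$. Let $\Delta(a),\nabla(a)\in\mathcal D$ be the $!$- and $*$-extensions of the same shifted local system. They are not assumed to be perverse.

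View $\mathrm{Gr}$ as the space of lattices $\mathfrak L\subset K^n$, with base point $\mathfrak L_0=O^n$. On $\mathrm{Gr}^{\varepsilon_1}\cong\mathbb{RP}^{n-1}$, let $\mathcal V$ be the constant sheaf, and let $\mathcal V'$ be the orientation system of the line bundle $\mathfrak L_0/\mathfrak L$. Both are perverse in degree zero.

The cell $S_{\varepsilon_i}\cap\mathrm{Gr}^{\varepsilon_1}$ has orientation character $\sum_{j>i}(\varepsilon_i+\varepsilon_j)=\gamma(\varepsilon_i)$. On this cell $\mathfrak L_0/\mathfrak L$ is spanned by the $i$-th standard vector. So $\omega(\mathcal V)$ has a basis $e_i$ of weights $a_i$, and $\omega(\mathcal V')$ has a basis $e_i'$ of weights $a_i'$.

### 4.2. The $R$-matrices

For weights $a=(\mu,\eta)$ and $b=(\nu,\theta)$, the leading coefficient in Lemma 2.2 is

$$
\beta(a,b)=(-1)^{h(\mu)h(\nu)+(\gamma(\mu)+\eta)\cdot\nu}.
$$

It follows that $\beta(a_i,a_i)=1$, that $\beta(a_i',a_i')=-1$, and that

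$$
\beta(a,b)\beta(b,a)=(-1)^{\sum_{i\ne j}\mu_i\nu_j+\eta\cdot\nu+\theta\cdot\mu}.\tag{3}
$$

The $2n$ elements $a_i,a_i'$ form a basis of $A/2A$. For any two distinct members of this basis, (3) equals $-1$.

We may multiply $J^+$ by any bicharacter $\tau:A\times A\to\{\pm1\}$ and still have a monoidal structure. This multiplies $\beta(a,b)$ by $\tau(a,b)\tau(b,a)$ and leaves (3) unchanged. Choose $\tau$, once and for all, so that

$$
\beta(a_i,a_j)=-\beta(a_i',a_j')=\begin{cases}1&i\ge j,\\-1&i<j,\end{cases}
\qquad \beta(a_i,a_j')=1,\qquad\beta(a'_j,a_i)=-1.\tag{4}
$$

From now on $R$ refers to this monoidal structure, and $\omega$ takes values in ordinary vector spaces.

**Proposition 4.1.** *With $\mathrm{flip}(v\otimes w)=w\otimes v$, we have*

$$
R_{\mathcal V,\mathcal V}=1+E,\qquad R_{\mathcal V',\mathcal V'}=-(1+E),\qquad R_{\mathcal V,\mathcal V'}=\mathrm{flip},\qquad R_{\mathcal V',\mathcal V}=-\mathrm{flip}.\tag{5}
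$$

*Proof.* The weights $a_i+a_j'$ are pairwise distinct. So in the two mixed cases only the leading term of Lemma 2.2 can occur, and (4) gives the formulas.

For $R=R_{\mathcal V,\mathcal V}$, Lemma 2.2 and (4) give scalars $r_{ij}$ such that

$$
R(e_i\otimes e_j)=\begin{cases}e_j\otimes e_i&i\ge j,\\-e_j\otimes e_i+r_{ij}\,e_i\otimes e_j&i<j.\end{cases}
$$

We must show that $r_{ij}=2$, and may assume $n\ge2$.

The sheaf $\mathcal V*\mathcal V$ is supported on $\mathrm{Gr}^{2\varepsilon_1}\sqcup\mathrm{Gr}^{\varepsilon_1+\varepsilon_2}$. The convolution map is an isomorphism over the open orbit and has fibre $\mathbb{RP}^1$ over the closed one. Since $R$ fixes $e_1\otimes e_1$, the endomorphism $c_{\mathcal V,\mathcal V}-1$ vanishes on the open orbit.

Its image $Q$ is therefore a local system on the closed orbit, placed in degree 1. By adjunction, $Q$ is a quotient of the restriction of $\mathcal H^1(\mathcal V*\mathcal V)$ to that orbit. The stalk of this restriction is $H^1(\mathbb{RP}^1)$, so $Q$ has rank at most one.

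The closed orbit is a Grassmannian, and $S_{\varepsilon_i+\varepsilon_j}$ meets it in a Schubert cell. Hence $R-1$ has rank at most one on the span of $e_i\otimes e_j$ and $e_j\otimes e_i$. Its matrix there is

$$
\begin{pmatrix}r_{ij}-1&1\\-1&-1\end{pmatrix},
$$

which forces $r_{ij}=2$.

The same argument applies to $-c_{\mathcal V',\mathcal V'}$, because $H^1$ of any rank one local system on a circle has dimension at most one. ∎

### 4.3. The Frobenius relation

By Theorem C and Tannakian reconstruction [EGNO, §§1.10 and 5.4], $\omega$ identifies $\mathcal P$ monoidally with the finite-dimensional comodules over a bialgebra $B$. Let $\bar x_{ij},\bar y_{ij}\in B$ be the matrix coefficients of $\omega(\mathcal V)$ and $\omega(\mathcal V')$.

**Proposition 4.2.** *After rescaling the $e_i'$, there is a bialgebra map $\widehat H\to B$ with $x_{ij}\mapsto\bar x_{ij}$ and $y_{ij}\mapsto\bar y_{ij}$.*

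*Proof.* The operators (5) are maps of $B$-comodules. So the $\bar x_{ij}$ satisfy (1), the $\bar y_{ij}$ satisfy (1), and the two families commute.

Form the perverse sheaf $\ker E/\operatorname{im}E$ from $\mathcal V*\mathcal V$, and also from $\mathcal V'*\mathcal V'$. Each has the weights $2a_i=2a_i'=(2\varepsilon_i,0)$, with multiplicity one. Only one of these lies in $A^+$. So both sheaves are simple and isomorphic to $\mathrm{IC}(2\varepsilon_1,0)$.

An isomorphism between them sends $e_i\otimes e_i$ to a nonzero multiple of $e_i'\otimes e_i'$. Rescale the $e'_i$ by square roots so that these multiples equal 1. This does not affect (5). Comparing matrix coefficients now gives $\bar x_{ij}^2=\bar y_{ij}^2$.

Finally, each of the two determinants is a group-like element of $B$. It corresponds to a perverse sheaf with $\omega=\omega_{(1,\dots,1)}$ of dimension one. Such a sheaf is a rank one skyscraper at $t\mathfrak L_0$, so it is invertible under convolution. Hence both determinants are invertible in $B$. ∎

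We obtain an exact faithful monoidal functor

$$
\Phi:\mathcal C\to\mathcal P,\qquad \Phi V=\mathcal V,\quad\Phi V'=\mathcal V',
$$

such that $\omega\Phi$ is the forgetful functor, compatibly with weights. Comparing weights gives the following.

**(T)** For $a=(\lambda,\eta)\in A^+$, the sheaf $\Phi L(a)$ contains $\mathrm{IC}(a)$ once. Its other composition factors are of the form $\mathrm{IC}(\nu,\theta)$ with $\nu<\lambda$.

**Lemma 4.3.** *For all $M,M'\in\mathcal C$, the operator $R_{\Phi M,\Phi M'}$ is a map of $\widehat H$-comodules. These operators form the unique braiding on $\mathcal C$ given by (5), and $\Phi$ is braided.*

*Proof.* The first assertion holds for $M,M'\in\{V,V'\}$ by (5). In each variable it passes to direct sums and subquotients by naturality, and to tensor products by Lemma 2.1. It passes to duals because the braiding with a dual object is built from evaluation, coevaluation and the inverse braiding.

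These operations generate $\mathcal C$ from $V$ and $V'$, since the matrix coefficients of $V$, $V'$ and their duals generate $\widehat H$. This also gives uniqueness. The braiding axioms follow from faithfulness of $\Phi$. ∎

## 5. The Steinberg block

### 5.1. Two central operators

By the antipode formula in (Q1), the map

$$
\iota:\mathbb C\to V^*\otimes V,\qquad 1\mapsto\sum_i(-1)^{\delta_i}e_i^*\otimes e_i
$$

is a morphism in $\mathcal C$. So is the evaluation map $\mathrm{ev}:V^*\otimes V\to\mathbb C$. For $F\in\mathcal D$, define an endomorphism of $F$ by

$$
z_F=(\Phi(\mathrm{ev})*1)\circ(1*c_{F,\mathcal V}\,c_{\mathcal V,F})\circ(\Phi(\iota)*1).
$$

Define $z'_F$ in the same way using $V'$. Both are natural in $F$ and commute with shifts. Consequently, if $(z,z')$ acts on two objects by different pairs of scalars, there are no maps between them in any degree.

**Lemma 5.1.** *For $a=(\lambda,\eta)\in A^+$, the operators $z$ and $z'$ act on $\Phi L(a)$, $\Delta(a)$ and $\nabla(a)$ by*

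$$
z(a)=\sum_i(-1)^{\delta_i+|\lambda|+\lambda_i+\eta_i},\qquad z'(a)=\sum_i(-1)^{\delta_i+|\lambda|+\eta_i}.
$$

*We have $z(a)=z'(a)=n$ if and only if $a$ is a Steinberg weight.*

*Proof.* By Lemma 4.3, the action of $z$ on $\Phi L(a)$ comes from an endomorphism of the simple object $L(a)$. So it is a scalar. We compute it on a vector $v$ of highest weight $a$.

By Lemma 2.2, $R(e_i\otimes v)=\beta(a_i,a)\,v\otimes e_i$, with no further terms. Also $R(v\otimes e_i)$ is $\beta(a,a_i)\,e_i\otimes v$ plus terms whose first factor is $e_k$ with $k<i$. Pairing with $e_i^*$ kills these extra terms. Thus

$$
z(a)=\sum_i(-1)^{\delta_i}\beta(a,a_i)\beta(a_i,a),
$$

and (3) gives the formula. The calculation for $z'$ is the same.

By (T) and naturality, the same scalars act on $\mathrm{IC}(a)$. The objects $\Delta(a)$ and $\nabla(a)$ have only scalar endomorphisms. The nonzero maps $\Delta(a)\to\mathrm{IC}(a)\to\nabla(a)$ show that the scalars agree.

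Both sums equal $n$ exactly when all the exponents are even. This means $\lambda\equiv0$ and $\eta\equiv\delta$ modulo 2. ∎

Put $X_\kappa=\Phi L(s_\kappa)$.

**Corollary 5.2.** *The $*$- and $!$-restrictions of $X_\kappa$ to $\mathrm{Gr}^\lambda$ vanish unless $\lambda=2\delta+2\kappa'$ with $\kappa'$ dominant. Moreover, $X_0\cong\Delta(s_0)\cong\nabla(s_0)$.*

*Proof.* Suppose the $*$-restriction is nonzero. Its top cohomology sheaf gives a nonzero map $X_\kappa\to\nabla(\lambda,\eta)[i]$ for some $\eta$ and $i$. By Lemma 5.1, $(\lambda,\eta)$ is a Steinberg weight. For the $!$-restriction, use its bottom cohomology sheaf and $\Delta(\lambda,\eta)$.

By (T), $X_0$ is supported on $\overline{\mathrm{Gr}^{2\delta}}$, and on the open orbit it is the local system labelled $s_0$. The only dominant $\kappa'\le0$ is $0$. So both restrictions of $X_0$ to every boundary orbit vanish. ∎

### 5.2. A stalk calculation

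Let $w_0$ be the permutation that reverses coordinates.

**Lemma 5.3.** *Let $W\in\mathcal P$ be supported on lattices with $t^2\mathfrak L_0\subset\mathfrak L\subset\mathfrak L_0$. Let $a=(\lambda,\eta)\in A^+$, and suppose $\lambda'_i-\lambda'_{i+1}\ge2$ for all $i$. Then the total dimension of a stalk of $W*\Delta(a)$ on $\mathrm{Gr}^{\lambda'}$ is $\dim\omega_{w_0(\lambda'-\lambda)}(W)$.*

*Proof.* Put $\xi=w_0\lambda'$. We compute the stalk at $\mathfrak L'=t^\xi\mathfrak L_0$. By proper base change it is the cohomology of a complex on $\operatorname{supp}W$, whose stalk at $\mathfrak L=g\mathfrak L_0$ is $W_{\mathfrak L}\otimes\Delta(a)_{g^{-1}\mathfrak L'}$.

Let $\mathfrak L\in S_\nu\cap\operatorname{supp}W$. Then $0\le\nu_i\le2$ for all $i$. Choose $g$ in Hermite normal form. It is upper triangular with diagonal $t^\nu$, has entries in $O$, and depends continuously on $\mathfrak L\in S_\nu\cap\operatorname{supp}W$.

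The unipotent matrix $gt^{-\nu}$ has entries in $t^{-2}O$. Since $\xi_j-\xi_i\ge2$ for $i<j$, this matrix fixes $\mathfrak L'$. Therefore

$$
g^{-1}\mathfrak L'=t^{\xi-\nu}\mathfrak L_0 .
$$

So on $S_\nu\cap\operatorname{supp}W$, our complex is $W$ tensored with the fixed stalk $\Delta(a)_{t^{\xi-\nu}}$.

The coweight $\xi-\nu$ is antidominant. Hence that stalk is zero unless $\xi-\nu=w_0\lambda$, in which case it has dimension one. The cohomology is therefore a shift of $H^*_c(S_\nu,W)$ for this single $\nu$. ∎

**Proposition 5.4.** *For every dominant $\kappa$, we have $X_\kappa\cong\Delta(s_\kappa)$.*

*Proof.* This holds for $\kappa=0$ by Corollary 5.2. It is unaffected by adding multiples of $(1,\dots,1)$ to $\kappa$, which only translates and shifts the sheaves. So it suffices to pass from $\kappa$ to each dominant $\kappa+\varepsilon_I$, where $\varepsilon_I=\sum_{i\in I}\varepsilon_i$.

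Fix $k$, and let $W=\Phi((\wedge^k\mathbb C^n)^{\mathrm{Fr}})$. Its weights are $(2\varepsilon_I,0)$ with $|I|=k$, each occurring once. Its support is therefore $\overline{\mathrm{Gr}^{2(\varepsilon_1+\dots+\varepsilon_k)}}$, so Lemma 5.3 applies. The induction hypothesis and the Pieri rule give

$$
W*\Delta(s_\kappa)\cong W*X_\kappa\cong\bigoplus_{\substack{|I|=k\\ \kappa+\varepsilon_I\text{ dominant}}}X_{\kappa+\varepsilon_I}.
$$

By Corollary 5.2, this sheaf has stalks only on orbits $\mathrm{Gr}^{2\delta+2\kappa'}$ with $\kappa'$ dominant. By Lemma 5.3, the stalk there has dimension one if $\kappa'=\kappa+\varepsilon_I$ for some $I$ with $|I|=k$, and is zero otherwise.

Each summand on the right already contributes dimension one on its own open orbit. So no summand has any other nonzero stalk. ∎

## 6. Proofs of the main results

### 6.1. Proof of Theorem A

Compose $D^b(\Phi)$ with the realization functor $D^b(\mathcal P)\to\mathcal D$ of [BBD, §3.1]. This gives a $t$-exact triangulated functor $\Phi:D^b(\mathcal C)\to\mathcal D$. Call $M'\in\mathcal C$ *good* if

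$$
\operatorname{Ext}^i_{\mathcal C}(M,M')\longrightarrow\operatorname{Hom}_{\mathcal D}(\Phi M,\Phi M'[i])\tag{6}
$$

is bijective for all $M\in\mathcal C$ and all $i$.

**Step 1: $\mathrm{St}$ is good.** By the five lemma we may take $M=L(a)$. By Lemma 3.1, the left side of (6) is $\mathbb C$ if $a=s_0$ and $i=0$, and is zero otherwise.

If $a$ is not a Steinberg weight, the right side vanishes by Lemma 5.1. If $a=s_\kappa$, Corollary 5.2 and Proposition 5.4 identify it with

$$
\operatorname{Hom}_{\mathcal D}(\Delta(s_\kappa),\nabla(s_0)[i]).
$$

For $\kappa\ne0$ this vanishes by adjunction. For $\kappa=0$ it is $H^i$ of the classifying space of the stabilizer of $t^{2\delta}$. Since $2\delta$ is regular, that stabilizer is homotopy equivalent to the finite group $\{\pm1\}^n$. So we get $\mathbb C$ in degree zero, spanned by the identity, and nothing else.

**Step 2: every object is good.** The category $\mathcal C$ is rigid, and a monoidal functor preserves duals. For any $M''\in\mathcal C$, we may therefore move $M''$ across both sides of (6) by adjunction. It follows that $\mathrm{St}\otimes M''$ is injective and good.

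Every $M'$ embeds by coevaluation in the good injective object $I=\mathrm{St}\otimes\mathrm{St}^*\otimes M'$. Compare the long exact sequences attached to

$$
0\to M'\to I\to I/M'\to0 .
$$

In degree zero, (6) is bijective for $I$, and it is injective for $I/M'$ because $\Phi$ is faithful on $\mathcal C$. So it is bijective for every $M'$. For $I$, both sides vanish in positive degrees. Induction on $i$ now gives bijectivity in all degrees. Hence $\Phi:D^b(\mathcal C)\to\mathcal D$ is fully faithful.

**Step 3: essential surjectivity.** The essential image is a triangulated subcategory. By (T) and induction on $\lambda$, it contains every $\mathrm{IC}(\lambda,\eta)$. So it is all of $\mathcal D$.

A $t$-exact equivalence between these bounded $t$-structures restricts to an equivalence of hearts. That equivalence is monoidal by construction and braided by Lemma 4.3. ∎

In particular $\Phi L(a)=\mathrm{IC}(a)$, and we get a factorization of every simple perverse sheaf.

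**Corollary 6.1.** *For $\mu$ dominant and $\mu'\in X_1$,*

$$
\mathrm{IC}(\mu+\mu',\ \mu'\bmod2)\cong\mathrm{IC}(\mu,0)*\mathrm{IC}(\mu',\ \mu'\bmod 2).
$$

*Its character $\sum_\nu(\dim\omega_\nu)\,e^\nu$ equals $\operatorname{ch}L(\mu)\cdot\operatorname{ch}L(\mu')$.*

For $n=2$ and $|\mu+\mu'|$ odd, one of the two factors is a Steinberg comodule, up to a determinant and a Frobenius pullback. This accounts for the single copy of the quantum group seen in [MT].

### 6.2. Proof of Corollary B

The affine Grassmannian of $SL_n$ is the degree zero component of $\mathrm{Gr}$. Under $\Phi$, the perverse sheaves on this component correspond to $\mathcal C_0$.

The subgroup $G^+=\{g\in GL_n(O):\det g(0)>0\}$ has index two. It is the product of $SL_n(O)$ with a contractible group of scalars that acts trivially on $\mathrm{Gr}$. So the $SL_n(O)$-equivariant and $G^+$-equivariant derived categories agree.

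Restriction and induction between $GL_n(O)$ and $G^+$ are $t$-exact, conservative and adjoint on both sides. The monad $\operatorname{Ind}\operatorname{Res}$ is convolution with the algebra $\mathbb C\oplus\mathrm{sgn}$ of functions on $GL_n(O)/G^+$, placed at the base point.

The skyscraper $\mathrm{sgn}$ has weight $(0,(1,\dots,1))$, so it is $\Phi(\mathbb Cu)$. After rescaling a generator, the algebra is therefore $\Phi(\mathbb C\oplus\mathbb Cu)$. The Barr–Beck theorem identifies the perverse heart for $SL_n$ with $\mathcal C_{SL}$.

Every $G^+$-equivariant perverse sheaf $F$ embeds in $\operatorname{Res}\operatorname{Ind}F$, and hence in $\operatorname{Res}\Phi I$ for some injective $I\in\mathcal C_0$. For perverse $F'$ and $i>0$, Theorem A gives

$$
\operatorname{Hom}(F',\operatorname{Res}\Phi I[i])=\operatorname{Hom}(\operatorname{Ind}F',\Phi I[i])=0 .
$$

Dimension shifting, as in Step 2, shows that the realization functor for $SL_n$ is fully faithful. Its image contains the heart, so it is an equivalence.

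Finally, $SL_n(\mathbb R)$ is connected, and its symmetric variety is $SL_n/SO_n$. The $t$-exact equivalence of [CN2, Theorem 1.1] transfers both statements to the relative Satake category. ∎
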